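# Constant recourse makes online metric matching almost constant-competitive

Claude

*Autonomous unpublished manuscript*

## Abstract

In online metric matching, requests arrive one at a time and must be assigned to distinct servers at low total distance. Reassigning earlier requests is known to give a constant competitive ratio on the line. In general metric spaces, however, the best known guarantee is a logarithmic ratio with logarithmically many reassignments per request. We introduce *capped matching*, a deterministic primal–dual procedure that leaves some requests unmatched and does a bounded amount of work at each distance scale, in every metric space.

We then turn it into a complete assignment by two further procedures. *Parking* serves the unmatched requests, and *merging* replaces augmenting paths by a small hierarchy of transport plans.

The resulting algorithm is $O(\alpha(t))$-competitive after $t$ requests and makes $O(t)$ reassignments in total, where $\alpha$ is the inverse Ackermann function. With another choice of parameter, it is $O(1)$-competitive with $o(\log^* t)$ amortized reassignments.

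## 1 Introduction

Online metric matching was introduced by Kalyanasundaram and Pruhs (1993) and Khuller, Mitchell and Vazirani (1994). When assignments are irrevocable and there are $n$ servers, the optimal deterministic competitive ratio is $2n-1$. Randomization gives $O(\log^2 n)$ (Bansal et al., 2014), but cannot go below $\Omega(\log n)$ (Meyerson et al., 2006). Even on the line, the ratio is $\Omega(\sqrt{\log n})$ (Peserico and Scquizzato, 2021).

These barriers have led to the study of *recourse*, in which earlier assignments may be revised. For the online Steiner tree, one change per arrival already yields a constant ratio (Gu et al., 2016). For matching, Matuschke et al. (2019) obtained constant guarantees in a two-stage model. On the line, Gupta et al. (2020) and Megow and Nölke (2020) achieved a constant ratio with $O(\log n)$ amortized recourse. Das et al. (2026) lowered the ratio to $1+\varepsilon$, and Harada (2026) reached ratio $3+\varepsilon$ with amortized recourse $O_\varepsilon(\sqrt{\log n})$.

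The analyses on the line depend on the structure of intervals. For general metrics, the best result we know is that of Gupta et al. (2020): ratio $O(\log n)$, with $O(\log n)$ reassignments of each request. It has remained open whether a constant ratio is possible there with small recourse, even if polylogarithmic amortized recourse is allowed.

We consider a finite set $S$ of servers in a metric space with distance $d$, and a sequence of at most $|S|$ requests. Servers and requests are distinct *vertices*, although they may share a location. After step $t$, the algorithm assigns the first $t$ requests to distinct servers. Its *cost* is the sum of the assigned distances, and $\mathrm{OPT}_t$ is the least possible cost. Its *recourse* up to time $t$ is the number of times a request has changed server between consecutive steps.

We answer the question above positively. For every $k\ge1$, we obtain ratio $O(k)$ with an amortized recourse at level $k$ of the inverse Ackermann hierarchy (Theorem 3.4). With constant amortized recourse, the ratio is $O(\alpha(t))$ (Corollary 3.5). The algorithms are deterministic, and the bounds do not depend on the metric or on $|S|$.

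The main new ingredient is a cap on the dual variables that varies slowly in space and only increases in time. Section 2 introduces this cap and states its consequences. Section 3 builds the assignment and gives the main results. The proofs are in the appendices.

## 2 From robust matching to capped matching

Until Section 3.4, the instance is *normalized*: we know an integer $m$ such that there are at most $m$ requests, and the whole sequence has a matching $M^*$ of cost at most $m$.

### 2.1 Introduction to robust matching

The Robust Matching algorithm of Raghvendra (2016) is a version of the Hungarian method in which adding an edge costs more than removing it saves. We use the following form of its constraints. An auxiliary matching $M$ is kept together with values $y\ge0$ on the vertices, such that

$$y(r)-y(s)\le 2d(r,s)\quad\text{for every arrived request } r \text{ and every } s\in S, \tag{1}$$

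$$y(r)-y(s)\ge d(r,s)\quad\text{for every }(r,s)\in M. \tag{2}$$

A server not covered by $M$ is *free*. We write $H$ for the set of free servers and require $y=0$ on $H$. These conditions keep the cost of $M$ within twice the optimum. They do not prevent long augmenting paths from occurring many times.

### 2.2 Motivations of capped matching

Consider a request that is equally far from many servers. Once it is matched, the next request can arrive at its server and force another long augmentation, and this can be repeated. It is better to keep the first request outside $M$ until its alternatives become scarce. Delayed augmentations of this kind also appear in the work of Kuo (2026) on matching with delays. Here the delay is governed by the supply of servers.

Each free server $h$ has an integer *counter* $q(h)$, initially $1$, which increases when the server is overdemanded. The *depth* and the *level* of a point $x$ are

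$$\omega(x)=\min_{h\in H}\{q(h)^2+d(x,h)\},\qquad \ell(x)=\lfloor\log_2\omega(x)\rfloor .$$

The level of an edge $(r,s)$ is the level of $r$. The set $H$ will only shrink, so $\omega\ge1$ is nondecreasing in time. It is also $1$-Lipschitz in $x$. If $H$ becomes empty, the sequence is over and we leave $\omega$ unchanged.

For a small absolute constant $\gamma\le 1/160$, fixed in Appendix A, we impose the cap

$$y(x)\le\gamma\,\omega(x)\quad\text{for every vertex }x. \tag{3}$$

A request that reaches its cap waits until its depth has grown.

### 2.3 The capped matching algorithm

A request $u$ starts to wait by opening a *ticket*, of level $j=\ell(u)$ and radius $D=2^{j+2}$. Both values stay fixed while the ticket is open. A free server $h$ is *eligible* for the ticket if

$$q(h)^2+d(u,h)<D .$$

The ticket closes as soon as no server is eligible, that is, as soon as $\omega(u)\ge D$.

Each open ticket has eight *bidders*. The life of a bidder is divided into *rounds*, and the first round starts when the ticket opens. A server is *valid* for a bidder if it was eligible at the start of the current round and, since then, has stayed free and kept the same counter.

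A bidder is *placed* if it holds a valid server. Different bidders hold different servers, and new bidders are unplaced. When a server leaves $H$, its holder becomes unplaced. The bidders serve only to set the counters, in the manner of the ascending auction of Demange, Gale and Sotomayor (1986).

The algorithm uses two operations.

**Search from an unmatched request $u$.** Direct a pair $(r,s)\notin M$ from $r$ to $s$ when (1) is an equality. Direct an edge $(r,s)\in M$ from $s$ to $r$ when (2) is an equality. Raise $y$ at unit speed on the set of vertices reachable from $u$, enlarging this set as new equalities appear. Stop when it contains a free server or a request $v$ with $y(v)=\gamma\omega(v)$.

Choose a simple directed path from $u$ to such a vertex. Its edges outside $M$ are *created* and its edges in $M$ are *removed*. If the path ends at a server, that server leaves $H$. If it ends at a request $v$, possibly $u$ itself, then $v$ is now unmatched and opens a ticket.

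**Insertion of an unplaced bidder.** Starting from this bidder, go from bidders to their valid servers and from servers to their holders. If an unheld server is reached, shift the bidders along a path to it.

Otherwise, every reached server is held by a reached bidder. Increase the counter of each reached server by one. All reached bidders end their round and become unplaced. Those whose ticket is still open start a new round.

> **Algorithm 1: one step of capped matching**
>
> **Input:** a new request $r$, with $y(r)=0$.
>
> Repeat until neither rule applies:
> 1. If some unmatched request has no open ticket, search from it.
> 2. Otherwise, if some bidder is unplaced, insert it.

We summarize each search path by a few arcs, using the levels at the time of the search. From its first vertex $p$, of level $j$, follow the path to the first vertex $p'$ whose level is outside $\{j-1,j,j+1\}$, or to the last vertex if there is none. The arc $(p,p')$ is a *move* with *label* $j$. Continue in the same way from $p'$. A path without edges produces no move.

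### 2.4 Comparison with the offline optimum

We first record that the procedure is well defined. Let $U$ be the set of arrived requests not covered by $M$.

**Lemma 2.1.** *Algorithm 1 terminates and preserves (1)–(3). The values $y$ never decrease, and they vanish on $H$. Moreover,*

$$\sum_{(r,s)\in M}d(r,s)+\sum_{u\in U}y(u)\le 2m .$$

The central estimate bounds the work done at each level during the whole run. Raghvendra (2018) proved a level-by-level bound for Robust Matching on the line. The cap makes such a bound possible in every metric.

**Lemma 2.2.** *There is an absolute constant $C$ such that the following hold for every $j\ge0$.*

1. *At most $Cm2^{-j}$ tickets have level $j$, and at most $Cm2^{-j}$ moves have label $j$.*
2. *The edges that have level $j$ when they occur on a search path have total length at most $Cm$, counted with multiplicity.*
3. *The edges whose level passes from below $j$ to at least $j$ while they belong to $M$ have total length at most $Cm$.*

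We also need to inspect different levels at different times. Let $w_j(t)$ be the total length of the edges of $M$ of level $j$ after step $t$, with $w_j(0)=0$.

**Lemma 2.3.** *For all times $t_0\ge t_1\ge t_2\ge\cdots$, we have $\sum_j w_j(t_j)\le18m$.*

Finally, the bidders certify that waiting requests have servers to spare, and that this certificate rarely changes.

**Lemma 2.4.** *There are $O(m)$ rounds in total. With hindsight, one can give a* private server *to each round that is in progress at the end of some step, so that the following holds. At the end of every step, the rounds in progress have distinct private servers, each of which is free and lies within the radius of the corresponding ticket.*

These four lemmas are proved in Appendix A.

## 3 Sequential strategy with few reassignments

### 3.1 From arcs to assignments

An arc $(p,p')$ has length $d(p,p')$ and *boundary* $\delta_p-\delta_{p'}$. Boundaries of multisets of arcs are added and denoted by $\partial$. Edges of $M$ are directed from request to server. It suffices to maintain arcs with the right boundary.

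**Lemma 3.1.** *Suppose that after each step $t$ we have a multiset of arcs with boundary*

$$\sum_{r\text{ arrived}}\delta_r-\sum_{s\in T_t}\delta_s,\qquad T_t\subseteq S .$$

*Then we can maintain an assignment whose cost is at most the total length of the arcs. Its recourse is at most the number of arc deletions plus the number of times a server leaves $T_t$.*

The moves made so far have total boundary $\partial M$. Two tasks remain. We need arcs from the waiting requests to distinct free servers. We also need a shorter substitute for the moves, since Lemma 2.2 bounds their total length only by $O(m\log m)$.

### 3.2 Parking

Each open ticket is *parked* at a distinct free server, independently of the servers held by its bidders. A free server is *vacant* if no ticket is parked there. It is *released* when a ticket leaves it. Each ticket carries a time stamp. Its *safe* servers are the free servers within its radius that have not been released since that stamp.

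> **Algorithm 2: parking, at the end of each step**
>
> 1. Tickets whose server has left $H$ lose that server. Closed tickets that are still parked release theirs.
> 2. Stamp the new open tickets. Park each open ticket without a server at a nearest vacant server.
> 3. While some set $W$ of open tickets has fewer than $6|W|$ safe servers in total: release the servers of $W$, then stamp all tickets of $W$, then park them one by one at nearest vacant servers.

Tickets opened and closed within one step are ignored. A vacant server exists whenever one is needed, because $|H|\ge|U|$.

Nearest-server rules are known to perform well when capacity is in excess (Kalyanasundaram and Pruhs, 2000; Arndt et al., 2023). The third instruction preserves this behaviour when servers are released.

**Lemma 3.2.** *Algorithm 2 terminates and performs $O(m)$ parkings and releases during the whole run. After every step, the distances from the waiting requests to their parking servers sum to $O(m)$.*

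### 3.3 Merging

To *merge* a collection of moves is to replace it by a shortest multiset of arcs with the same boundary. By the triangle inequality, we may take an optimal pairing of the tails with the heads. Merging therefore does not increase the number of arcs.

Megow and Nölke (2020) and Harada (2026) rebuild matchings on the line in blocks of consecutive levels. We nest such blocks, following the Ackermann-type decompositions used for interval queries (Yao, 1982; Alon and Schieber, 1987). Define

$$A_0(i)=i+1,\qquad A_k(i)=A_{k-1}^{(i+1)}(i+1),$$

where the superscript denotes iteration. Set

$$\beta_k(t)=\min\{b\ge1:A_k^{(b)}(1)\ge t\},\qquad \alpha(t)=\min\{k\ge1:A_k(1)\ge t\}.$$

**The blocks.** A block of rank $0$ is a single level $[i,i+1)$, called a *leaf*. A block of rank $k\ge1$ starting at $i$ is the interval of levels $[i,A_k(i))$. Its children are the leaf $[i,i+1)$ followed by $i+1$ consecutive blocks of rank $k-1$.

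Fix $k\ge1$. The *root* has as children the leaf $[0,1)$ followed by $b$ consecutive blocks of rank $k$. We take the least $b\ge1$ for which the root contains every level up to $\log_2(Cm)$. Then $b=O(\beta_k(m))$, and the root contains every label by Lemma 2.2.

Every non-leaf block begins with a leaf child, so these blocks start at distinct levels. If such a block $B$ starts at $i_B$ and has $n_B$ children, its *tolerance* is

$$\theta_B=\frac{m}{(i_B+1)^2\,n_B}.$$

**The clocks.** Let $Y_i(t)$ be the total length, up to step $t$, of

- the edges on search paths whose level at that time lies in $[i-2,i+2]$, and
- the edges of $M$ whose level has passed from below $i$ to at least $i$.

Also let

$$Z_i(t)=\max_{t\ge t_i\ge t_{i+1}\ge\cdots}\ \sum_{j\ge i}w_j(t_j),\qquad V_i(t)=Y_i(t)+Z_i(t).$$

These quantities are known at time $t$ and are nondecreasing in $t$. By Lemmas 2.2 and 2.3, they are $O(m)$.

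> **Algorithm 3: merging, at the end of step $t$**
>
> Each non-leaf block $B$ has a time $\tau_B$, initially $0$.
>
> 1. Going down from the root, *reset* $B$ by setting $\tau_B=t$ if its parent was just reset, or if $V_i(t)-V_i(\tau_B)>\theta_B$ for an endpoint $i$ of one of its children.
> 2. A non-leaf block $B$ stores the merge of the moves with labels in $B$ made during steps $(\tau_{\mathrm{parent}(B)},\tau_B]$. For the root, the interval is $(0,\tau_B]$. This merge is recomputed only when $B$ is reset.
> 3. A leaf stores, unmerged, the moves with its label made since its parent was last reset.

Every move is accounted for in exactly one block. The stored arcs therefore have boundary $\partial M$.

**Lemma 3.3.** *After every step, the stored arcs have total length $O(km)$. During the whole run, $O(m\,\beta_k(m)^2)$ arcs are inserted or deleted.*

### 3.4 The complete algorithm

On a normalized instance, we apply Lemma 3.1 to the stored arcs together with the parking arcs. We remove the normalization by geometric estimates of the optimum and by freezing old requests, a device also used by Das et al. (2026).

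**Theorem 3.4.** *There is an absolute constant $C'$ with the following property. For every $k\ge1$, there is a deterministic online algorithm such that, in every metric space and at every time $t$,*

$$\text{cost}\le C'k\cdot\mathrm{OPT}_t,\qquad \text{recourse}\le C'\,t\,\beta_k(t)^2 .$$

The two ends of this trade-off are the results announced in the introduction.

**Corollary 3.5.** *In every metric space, deterministic online algorithms achieve each of the following guarantees at all times $t$:*

1. *ratio $O(1)$ with amortized recourse $o(\log^*t)$;*
2. *ratio $O(\alpha(t))$ with amortized recourse $O(1)$.*

Lemmas 3.2 and 3.3 are proved in Appendices B and C. The remaining proofs are in Appendix D.

## 4 Conclusion

A constant competitive ratio for online metric matching is possible in every metric space with almost constant amortized recourse. Constant amortized recourse in turn suffices for an inverse-Ackermann ratio. The proof uses no geometry beyond the triangle inequality.

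We have not optimized the constants. The recourse bound is amortized, so an individual request may be reassigned many times. We prove no lower bound, and in particular do not decide whether the ratio and the recourse can both be absolute constants.

## Appendix A. Theoretical guarantees for capped matching

For a function $f$ on the vertices and a pair $e=(r,s)$, write $[f](e)=f(r)-f(s)$ and $d_e=d(r,s)$.

### A.1 Invariants and termination

*Proof of Lemma 2.1.* A new request satisfies (1) and (3) with $y(r)=0$. Increases of $\omega$ preserve (3).

During a search, a matched request can be reached only through its partner. Hence (1) cannot become violated on an edge of $M$. Every other instance of (1) or (2) that loses slack produces a new reachable vertex when it becomes an equality. The search stops before a free server is raised and before a request exceeds its cap. For a server $s$ matched to $r$,

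$$y(s)\le y(r)-d(r,s)\le\gamma\omega(r)-d(r,s)\le\gamma\omega(s),$$

so (3) holds for servers too. The reachable set only grows, so the search ends. A created edge has $[y](e)=2d_e$ and therefore satisfies (2).

Next, consider a bidder of a level-$j$ ticket that starts a new round, and a server $h$ that is eligible at that moment. This server was eligible throughout all earlier rounds of the bidder. Its counter increased in each of them, either before the final insertion or during it. Since $q(h)^2<2^{j+2}$,

$$\text{a bidder of a level-}j\text{ ticket has at most }2^{j/2+1}\text{ rounds.} \tag{4}$$

When $u$ opens a ticket, $H$ is nonempty, and (1) gives $\gamma\omega(u)=y(u)\le2d(u,h)$ for $h\in H$. Ticket levels are thus bounded on any finite instance. Successive tickets of a request have increasing levels, so there are finitely many tickets, searches and rounds. Each insertion places a bidder or ends a round. A placed bidder becomes unplaced only when its round ends or its server leaves $H$. This proves termination.

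Finally, let $a\ge0$ be any function on the vertices. Since $y=0$ on $H$ and $y\ge0$,

$$\sum_{u\in U}y(u)a(u)+\sum_{e\in M}[ya](e)=\sum_{r\text{ arrived}}y(r)a(r)-\sum_{s\in S}y(s)a(s)\le\sum_{\substack{e=(r,s)\in M^*\\ r\text{ arrived}}}[ya](e). \tag{5}$$

Taking $a=1$ and using (1) and (2) gives the stated bound. ∎

We will use one more consequence of the cap. An edge $e=(r,s)$ of $M$ or of a search path satisfies $d_e\le y(r)\le\gamma\omega(r)$. Hence

$$(1-\gamma)\,\omega(r)\le\omega(s)\le(1+\gamma)\,\omega(r). \tag{6}$$

The levels of its endpoints differ by at most one. In particular, the path edges summarized by a move with label $j$ have levels in $[j-2,j+2]$.

### A.2 The work at one level

*Proof of Lemma 2.2.* Until $\gamma$ is fixed at the end of the proof, all implied constants are independent of $\gamma$. We use the following quantities.

- $N_j$ is the number of tickets of level $j$.
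- $Q_j$ is the number of searches that end at a server of level $j$.
- $K_j$ is the number of moves with label $j$.
- $P_j$ is the length in part 2 of the lemma.

Put $P=\max_jP_j$, which is finite, and $\Theta=m+\gamma P$. Counts and lengths with a negative index are zero. For $j\ge-1$, define

$$\chi_j(x)=\min\{1,\max\{0,\,2^{-j}\omega(x)-1\}\}.$$

This function is $2^{-j}$-Lipschitz and nondecreasing in time. It equals $0$ below level $j$ and $1$ above level $j$. For the analysis only, add a last update that sets $\omega=\infty$ everywhere.

A *lifetime* of an edge is a maximal period during which it belongs to $M$. Let $X_j$ be the sum, over all lifetimes of all edges $e=(r,s)$, of $d_e$ times the increase of $\chi_j(r)$ during the lifetime.

**Step 1: tickets and crossings.** Fix $j\ge0$. At each update of $\omega$, apply (5) with $a=\Delta\chi_j$, the increment caused by the update. If the update follows a search, use the matching obtained by that search. In all cases, (3) holds with the depth from before the update. We sum these inequalities over all updates.

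A pair $e=(r,s)$ that is present during a stretch of consecutive updates contributes

$$\sum[y](e)\,\Delta\chi_j(r)+\sum y(s)\,\Delta g,\qquad\text{where } g=[\chi_j](e). \tag{7}$$

Suppose first that $d_e\le2^j$. If $\Delta g\ne0$, then an endpoint has depth below $2^{j+1}$ before the update, so $y(s)\le3\gamma2^j$. In the second sum we may therefore replace $y(s)$ by the nondecreasing sequence $\min\{y(s),3\gamma2^j\}$. Since $|g|\le2^{-j}d_e$ at all times, summation by parts gives

$$\Big|\sum y(s)\,\Delta g\Big|\le2\cdot3\gamma2^j\cdot2^{-j}d_e=6\gamma d_e. \tag{8}$$

By (1) and (8), an edge of $M^*$ with $d_e\le2^j$ contributes at most $3d_e$. An edge of $M^*$ with $d_e>2^j$ contributes at most

$$\sum y(r)\,\Delta\chi_j(r)\le\gamma2^{j+1}\le3d_e .$$

The right-hand sides of (5) thus sum to at most $3m$.

On the left, a ticket of level $j-1$ has $y(u)\ge\gamma2^{j-1}$, and $\chi_j(u)$ rises from $0$ to $1$ while it is open. The terms from $U$ therefore sum to at least $\gamma2^{j-1}N_{j-1}$. By (2), the first sums in (7), taken over all lifetimes, total at least $X_j$.

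The second sum vanishes for a lifetime during which $g$ is always zero. In any other lifetime, (6) shows that the edge has level in $[j-1,j+1]$ at some moment. Then $d_e\le\gamma2^{j+2}\le2^j$, so (8) applies. Such a lifetime has at least one of three properties:

- the edge is created at level $j$ or $j+1$;
- the edge is removed at level $j-1$ or $j$;
- $\chi_j(r)$ rises from $0$ to $1$ during the lifetime.

These lifetimes have total length at most $3P+X_j$. We conclude that

$$\gamma2^{j-1}N_{j-1}+X_j-6\gamma(X_j+3P)\le3m .$$

Hence, for all $j$,

$$N_j=O\big(\Theta/(\gamma2^j)\big),\qquad X_j=O(\Theta). \tag{9}$$

**Step 2: searches ending at servers.** Let $j\ge4$. A free server $h$ of level $j$ has $q(h)^2\ge\omega(h)\ge2^j$. Its counter has therefore been increased at least $2^{j/2-2}$ times from values of at least $2^{j/2-1}$.

Each such increase ends a round of the bidder holding $h$, and different increases end different rounds. If that bidder's ticket has level $i$, eligibility gives $2^{i+2}>2^{j-2}$. By (4) and (9),

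$$2^{j/2-2}\,Q_j\le\sum_{i\ge j-3}8N_i\,2^{i/2+1}=O\big(\Theta/(\gamma2^{j/2})\big).$$

For $j<4$ we use $Q_j\le m$. In both cases, $Q_j=O(\Theta/(\gamma2^j))$.

**Step 3: moves.** If a move with label $j$ ends outside levels $[j-1,j+1]$, the depths of its endpoints differ by at least $2^{j-1}$. Its portion of the path is at least that long, so there are at most $5P/2^{j-1}$ such moves. Every other move with label $j$ is the last move of a search that ends at a ticket or a server of level in $[j-1,j+1]$. Since $P\le\Theta/\gamma$,

$$K_j=O\big(\Theta/(\gamma2^j)\big). \tag{10}$$

**Step 4: path lengths.** Let $\varphi_j=\chi_{j-1}-\chi_j$. This function is nonnegative and $2^{1-j}$-Lipschitz, and it vanishes outside levels $j-1$ and $j$. Let $F_j$ be the sum of $d_e\varphi_j(r)$ over all creations of edges $e=(r,s)$, evaluated at the time of the search. Let $R_j$ be the same sum over all removals.

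On a search path from $u$ to $v$, telescoping gives

$$\sum_{e\text{ created}}[y\varphi_j](e)-\sum_{e\text{ removed}}[y\varphi_j](e)=(y\varphi_j)(u)-(y\varphi_j)(v)\le(y\varphi_j)(u).$$

Write $[y\varphi_j](e)=[y](e)\,\varphi_j(r)+y(s)\,[\varphi_j](e)$. Here $[y](e)$ equals $2d_e$ for a created edge and $d_e$ for a removed edge. The last term vanishes unless $e$ has level in $[j-2,j+1]$, and it is then at most $8\gamma d_e$ in absolute value.

If the path has an edge and $\varphi_j(u)>0$, then its first move has label $j-1$ or $j$, and $y(u)\le\gamma2^{j+1}$. Summing over all paths with at least one edge and using (10),

$$2F_j-R_j\le\gamma2^{j+1}(K_{j-1}+K_j)+32\gamma P=O(\Theta).$$

Every removed edge was created earlier. During its lifetime, $\varphi_j(r)$ increased by no more than $\chi_{j-1}(r)$ did. Thus $R_j\le F_j+X_{j-1}$. Together with (9), the last two inequalities give $F_j,R_j=O(\Theta)$.

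Since $\varphi_j+\varphi_{j+1}=1$ at level $j$, we have $P_j\le F_j+R_j+F_{j+1}+R_{j+1}$. Consequently,

$$P\le C_0(m+\gamma P)$$

for an absolute constant $C_0$. Fix $\gamma=\min\{1/160,\,1/(2C_0)\}$. Then $P$ and $\Theta$ are $O(m)$, and parts 1 and 2 follow.

For part 3, there is nothing to prove when $j=0$. For $j\ge1$, a crossing edge was either created at level $j-1$, or saw $\chi_{j-1}(r)$ rise from $0$ to $1$. The total length is at most $P_{j-1}+X_{j-1}=O(m)$. ∎

### A.3 Different levels at different times

*Proof of Lemma 2.3.* Let $Z$ be the maximum of $\sum_jw_j(t_j)$ over all nonincreasing sequences of times. It is finite.

Fix $j$ and $t$, and apply (5) after step $t$ with $a=\eta:=\chi_{j-1}-\chi_{j+1}$. This function is $2^{1-j}$-Lipschitz, equals $1$ at level $j$, and vanishes outside levels $[j-1,j+1]$.

An edge $e=(r,s)$ of $M^*$ with $\eta(r)=0$ contributes at most zero. If $\eta(r)>0$, then $y(r)\le\gamma2^{j+2}$, and

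$$[y\eta](e)=[y](e)\,\eta(s)+y(r)\,[\eta](e)\le2d_e+8\gamma d_e\le3d_e .$$

An edge of $M$ contributes at least $d_e\eta(r)-y(s)\,|[\eta](e)|$. The subtracted term vanishes unless $e$ has level in $[j-2,j+2]$, and it is then at most $16\gamma d_e$. Writing $\ell_t$ for the level after step $t$, we obtain

$$w_j(t)\le3\sum_{\substack{(r,s)\in M^*\\ |\ell_t(r)-j|\le1}}d(r,s)+16\gamma\sum_{|i-j|\le2}w_i(t).$$

Set $t=t_j$ and sum over $j$. If a request $r$ is counted for both $j$ and $j'>j$, then

$$j'-1\le\ell_{t_{j'}}(r)\le\ell_{t_j}(r)\le j+1 .$$

Each request is therefore counted at most three times. For each fixed shift $\sigma$, we also have $\sum_jw_{j+\sigma}(t_j)\le Z$. Hence $Z\le9m+80\gamma Z$, which gives $Z\le18m$. ∎

### A.4 Private servers

*Proof of Lemma 2.4.* By (4) and Lemma 2.2, the number of rounds is at most $\sum_j8Cm2^{-j}\,2^{j/2+1}=O(m)$.

All bidders are placed at the end of every step. For a round in progress at such a time, take as its private server the last server that the bidder holds during the round. This server is valid from the start of the round until the bidder loses it. The loss happens only when its counter increases or it leaves $H$. In particular, it is free and within the radius at the end of every step that falls inside the round.

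Suppose that two rounds in progress at the end of the same step have the same private server. The two bidders cannot hold it simultaneously. So one of them loses it for the last time in its round, after that step, and the other holds it later. But that loss makes the server invalid for the rest of the other round, a contradiction. ∎

## Appendix B. Technical details for parking

*Proof of Lemma 3.2.*

**Number of operations.** Call a round in progress *stale* if its private server has been released since the stamp of its ticket. We track the number of stale rounds during the executions of Algorithm 2.

Each new round increases this number by at most one. So does each release, because private servers are distinct.

Suppose the third instruction is applied to a set $W$. Its $8|W|$ private servers are distinct, free and within the respective radii. Fewer than $6|W|$ of them are safe for their own ticket, so more than $2|W|$ rounds of $W$ are stale. The instruction performs $|W|$ releases, and afterwards no round of $W$ is stale. The number of stale rounds thus falls by more than $|W|$.

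There are $O(m)$ rounds and $O(m)$ releases by closed tickets. Hence the loop terminates, and the sets $W$ have total size $O(m)$. Every other parking is due to a new ticket or to a server leaving $H$. This proves the first claim.

**Cost.** Fix the end of a step, and identify each ticket with the location of its request. For an open ticket $z$, let $D_z$ be its radius and $L_z$ its parking distance.

Consider all moments since the stamp of $z$ at which some ticket was about to park. Let $v_z$ be the largest distance from $z$ to the set of vacant servers at any of these moments. The last parking of $z$ is one of them, so $L_z\le v_z$.

Call $z$ *large* if $v_z\ge4D_z$. Let $z$ be large, let $\sigma$ be a moment at which $v_z$ is attained, and let $h$ be currently safe for $z$. At time $\sigma$, the server $h$ was free and closer to $z$ than every vacant server. Some ticket $z'$ was therefore parked there.

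Since then, $h$ has neither been released nor left $H$. So $z'$ is still parked at $h$, and its stamp precedes $\sigma$. The triangle inequality at time $\sigma$ gives

$$v_{z'}\ge v_z-D_z-L_{z'}\ge\tfrac34v_z-v_{z'},$$

and hence $v_{z'}\ge v_z/3$.

When the loop has ended, Hall's theorem assigns six safe servers to each open ticket, all distinct. The tickets parked at those assigned to large tickets are then distinct, so

$$2\sum_{z\text{ large}}v_z\le\sum_zv_z .$$

It follows that $\sum_zv_z\le4\sum_zD_z+\frac12\sum_zv_z$, and therefore $\sum_zL_z\le8\sum_zD_z$. Finally, a ticket of the request $u$ has radius at most $4y(u)/\gamma$. Lemma 2.1 gives $\sum_zD_z\le8m/\gamma$. ∎

## Appendix C. Technical details for merging

*Proof of Lemma 3.3.* For an integer measure $\nu$ of total mass zero, let $\|\nu\|$ be the least length of a multiset of arcs with boundary $\nu$. It is symmetric and subadditive.

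**Moves and changes of $M$.** Let $M^{\ge i}_\tau$ consist of the edges of $M$ of level at least $i$ after step $\tau$. Let $G_i(\tau,\tau')$ be the boundary of the moves with label at least $i$ made during steps $(\tau,\tau']$.

The boundary of a move equals that of the created edges in its portion of the path, minus that of the removed edges. The measure $\partial M^{\ge i}$ changes through creations and removals at levels at least $i$, and through edges of $M$ whose level passes from below $i$ to at least $i$. The level of a path edge is within two of its label. Every discrepancy between the two sums is therefore counted by $Y_i$, and

$$\big\|G_i(\tau,\tau')-\partial M^{\ge i}_{\tau'}+\partial M^{\ge i}_{\tau}\big\|\le Y_i(\tau')-Y_i(\tau). \tag{11}$$

Choosing $t_i=\tau$ in the definition of $Z_i$ gives $Z_i(\tau)\ge w_i(\tau)+Z_{i+1}(\tau)$. Consequently,

$$\sum_{i\le l<j}w_l(\tau)\le Z_i(\tau)-Z_j(\tau). \tag{12}$$

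**Length.** Fix the end of step $t$ and a non-leaf block $B$. At every endpoint $i$ of a child of $B$, both $Y_i$ and $Z_i$ have increased by at most $\theta_B$ since $\tau_B$.

A leaf child of $B$ therefore stores length at most $\theta_B$. A non-leaf child $B'=[i,j)$ stores length

$$\|G_i(\tau_B,\tau_{B'})-G_j(\tau_B,\tau_{B'})\| .$$

By (11) and (12), this is at most

$$2\theta_B+\big(Z_i(\tau_B)-Z_j(\tau_B)\big)+\big(Z_i(\tau_{B'})-Z_j(\tau_{B'})\big)\le4\theta_B+2\big(Z_i(t)-Z_j(t)\big).$$

Blocks of the same rank are disjoint, and $Z_i(t)$ is nonnegative and nonincreasing in $i$. For each of the $k$ positive ranks, the differences $Z_i(t)-Z_j(t)$ thus sum to at most $Z_0(t)\le18m$.

The root stores a shortest multiset with the boundary of an earlier matching $M$. By Lemma 2.1, its length is at most $2m$. Since non-leaf blocks start at distinct levels, the total stored length is at most

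$$2m+36km+4\sum_Bn_B\theta_B\le2m+36km+4m\sum_{i\ge0}(i+1)^{-2}=O(km).$$

**Number of changes.** Each move is inserted into a leaf at most once, which accounts for $O(m)$ insertions.

A block that is reset together with its parent stores nothing afterwards. Any other reset of $B$ requires one of $n_B+1$ clocks to have advanced by more than $\theta_B$ since the previous reset. Each clock is bounded by $O(m)$, so there are $O(n_B^2(i_B+1)^2)$ such resets. By Lemma 2.2, each of them inserts $O(m2^{-i_B})$ arcs.

The root has $n_B=b+1$ and $i_B=0$. Every other non-leaf block has $n_B=i_B+2$. The number of insertions is therefore

$$O(mb^2)+O\Big(m\sum_{i\ge1}(i+2)^42^{-i}\Big)=O\big(m\,\beta_k(m)^2\big).$$

There are no more deletions than insertions. ∎

## Appendix D. Technical details for the complete algorithm

*Proof of Lemma 3.1.* Add a source with an arc to every arrived request, and a sink with an arc from every server of $T_t$. Every original vertex now has equal in-degree and out-degree. At each such vertex, pair the incoming arcs with the outgoing arcs.

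Following these pairs from the source gives arc-disjoint trails, which take the requests to distinct servers. By the triangle inequality, the resulting assignment costs at most the total length of the original arcs.

After an update, keep every pair whose two arcs survive, and pair the other arcs arbitrarily. A request can change server only if an arc of its old trail was deleted. Each deleted arc lies on at most one trail. ∎

*Proof of Theorem 3.4.* Consider first a normalized instance. At the end of a step, every request outside $M$ has an open ticket. The stored arcs and the parking arcs therefore satisfy Lemma 3.1, with $T_t$ consisting of the servers covered by $M$ and the parking servers. A server leaves $T_t$ only after a release. By Lemmas 3.2 and 3.3, the cost is always $O(km)$ and the total recourse is $O(m\beta_k(m)^2)$.

Now take a general instance. While $\mathrm{OPT}_t=0$, assign each request to an unused server at its own location, and freeze the assignment. For $p\in\mathbb Z$, *phase* $p$ consists of the times at which

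$$4^{p-1}<\mathrm{OPT}_t\le4^p .$$

We maintain the following property. During phase $p$, the requests of earlier phases have a frozen matching $\Phi$ of cost at most $2\cdot4^{p-1}$.

At any time $t$ of the phase, start from each request of the phase and follow edges of an optimal matching and of $\Phi$ alternately. These paths are disjoint and end at servers not used by $\Phi$. Shortcutting them matches the requests of the phase to unfrozen servers at cost at most

$$\mathrm{OPT}_t+2\cdot4^{p-1}\le\Lambda:=\tfrac32\,4^p .$$

When a later phase begins, rematch the requests of phase $p$ optimally to the unfrozen servers and freeze them. The frozen cost becomes at most $2\cdot4^{p-1}+\Lambda=2\cdot4^p$, so the property is preserved. Each request is reassigned at most once in this way.

Within phase $p$, let $m$ be the least power of two that is at least the number of requests seen in the phase. Run the normalized algorithm on the unfrozen servers, with distances multiplied by $m/\Lambda$. When $m$ doubles, restart it and replay the requests of the phase. Switching to the new output costs at most $m$ reassignments.

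The cost at time $t$ is at most $2\cdot4^{p-1}+O(k\Lambda)=O(k)\,\mathrm{OPT}_t$. The values of $m$ used up to time $t$ sum to at most $4t$, and each is at most $2t$. Since $A_k(i)\ge2i$ for $k\ge1$, we have $\beta_k(2t)\le\beta_k(t)+1$. The recourse is therefore $O(t\,\beta_k(t)^2)$. ∎

*Proof of Corollary 3.5.* We have $A_1(i)=2i+2$ and $A_2(i)\ge2^i$, so $A_3(i)$ is at least a tower of $i$ twos. Hence $\beta_3(t)\le\log^*(\log^*t)+O(1)$, and Theorem 3.4 with $k=3$ gives the first claim.

For the second claim, choose $k=\alpha(m)$ in each run of the normalized algorithm in the preceding proof. Then $\beta_k(m)=1$, so the total recourse is $O(t)$. Moreover, $A_{k+1}(1)=A_k(A_k(2))\ge2A_k(1)$. This gives $\alpha(m)\le\alpha(2t)\le\alpha(t)+1$, so the ratio is $O(\alpha(t))$. ∎
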